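\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Zt}{\mathbb Z_2}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mass}{\mathbf M}
\newcommand{\ZC}{\mathcal Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lip}{\operatorname{Lip}}
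\newcommand{\eps}{\varepsilon}

\title{Minimal Varifolds and the Injectivity Radius:\\ Curvature-Free Mass Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M^n$ be a closed Riemannian manifold with injectivity radius $\iota$, and let $1\le k<n$. We show that $M$ contains a nonzero stationary integral $k$-varifold of mass at most
$C_n\Vol(M)\,\iota^{k-n}\log^{n-k}(2+\Vol(M)/\iota^n)$,
and that the $k$-width of $M$ obeys the same bound. Nothing is assumed about curvature or homology. For hypersurfaces with $3\le n\le7$ this gives a smooth embedded minimal hypersurface. The width estimate for hypersurfaces is sharp up to the constant, including the logarithm. We also prove a free-boundary version for domains. The geometric input is a curvature-free comparison theorem: below half the injectivity radius, the ratio $r^{-n}\Vol B(p,r)$ is nondecreasing up to a dimensional factor.
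\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold with $n\ge2$, and let $1\le k\le n-1$. By the work of Almgren and Pitts \cite{Almgren1965,Pitts1981}, $M$ contains a nonzero stationary integral $k$-varifold. Its mass is controlled by the \emph{$k$-width} $W_k(M)$, the min--max value of mass over families of $k$-cycles that sweep out $M$. We study upper bounds for these quantities that require no information on the curvature.

For $k=1$, Nabutovsky and Rotman bounded the least mass by $C_n\Vol(M)^{1/n}$ \cite{NR2004}. Their estimate for $k\ge2$ involves the homological filling functions of $M$, and it requires the homology to vanish in positive degrees below $k$ \cite{NR2006}. Volume alone cannot replace the filling functions, at least for the width: on the three-sphere, even volume and diameter together do not bound $W_2$ \cite{PS2020}. The classical companion of volume in curvature-free geometry is the injectivity radius. Bounds on these two invariants leave only finitely many homotopy types \cite{Yamaguchi1988}. To our knowledge it has been open whether they bound the least mass for any $k\ge2$, even for minimal surfaces in three-manifolds.

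We answer this question affirmatively in every dimension and codimension. Write $\iota$ for the injectivity radius of $M$, and put
\begin{equation}\label{eq:ratios}
 w=\frac{\Vol(M)}{\iota^n},\qquad
 \theta=\max_{p\in M}\frac{\Vol B(p,\iota/2)}{(\iota/2)^n}\le 2^nw .
\end{equation}
Both numbers are scale invariant. We construct a map $M\to\R^{n-k}$ all of whose fibers have volume bounded in terms of $\Vol(M)$ and $\iota$, and we apply min--max theory to the fibers (Theorems~\ref{thm:mass} and~\ref{thm:domains}). The main difficulty is to show that no tiny ball carries a large amount of volume. We do this by means of the geodesic flow (Theorem~\ref{thm:comparison}).

In dimension three, suppose that $\iota\ge1$. Then $M$ contains a smooth closed embedded minimal surface of area at most $C\Vol(M)\log(2+\Vol(M))$, where $C$ is an absolute constant.

Throughout the paper $M$ is as above and $m=n-k$. Cycles have coefficients in $\Zt$, and $B(p,r)$ is the closed metric ball. Unless stated otherwise, $c$, $C$ and $C_n$ are positive constants that depend only on $n$ and may change from line to line.

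\subsection{Main results}

The first theorem gives the bound for closed manifolds.

\begin{theorem}\label{thm:mass}
For every $1\le k\le n-1$,
\begin{equation}\label{eq:width}
 W_k(M)\le C_n\Vol(M)\left(\frac{\log(2+w)}{\iota}\right)^{n-k}.
\end{equation}
Moreover, there is a stationary integral $k$-varifold $V$ in $M$ with
\begin{equation}\label{eq:mass}
 0<\|V\|(M)\le C_n\Vol(M)\left(\frac{\log(2+w)}{\iota}\right)^{n-k}.
\end{equation}
If $k=n-1$ and $3\le n\le7$, the support of $V$ is a smooth closed embedded minimal hypersurface.
\end{theorem}

Up to the constant, \eqref{eq:width} is sharp for $k=n-1$ in every dimension $n\ge3$, and \eqref{eq:mass} is sharp for $n=16$ and $k=14,15$. In these cases the logarithm cannot be replaced by any function of slower growth; see Proposition~\ref{prop:sharp}.

Theorem~\ref{thm:mass} follows from an estimate for subsets, in which only the local ratio $\theta$ appears.

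\begin{theorem}\label{thm:domains}
Let $\Omega\subset M$ be compact with volume $v>0$, and set
\begin{equation}\label{eq:domainbound}
 A=\log^{m}(2+\theta)\,\bigl(v\,\iota^{-m}+\theta^{m/n}v^{k/n}\bigr).
\end{equation}
There is a map $F:M\to\R^m$, piecewise linear on a bilipschitz triangulation of $M$, such that
\begin{equation}\label{eq:fibers}
 \HH^k\bigl(\Omega\cap F^{-1}(y)\bigr)\le C_nA\quad\text{for every }y\in\R^m.
\end{equation}
If $\Omega$ is a connected domain with nonempty smooth boundary and $k\ge2$, then $\Omega$ contains a nonzero integral $k$-varifold, stationary with free boundary, of mass at most $C_nA$.
\end{theorem}

A bounded Euclidean domain can be placed in an arbitrarily large flat torus. There $\theta$ is a dimensional constant, and \eqref{eq:fibers} reduces to Guth's bound $C_nv^{k/n}$ \cite{Guth2007}.

Both theorems rest on the following comparison of concentric balls.

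\begin{theorem}\label{thm:comparison}
For every $p\in M$ and $0<r\le R\le\iota/2$,
\begin{equation}\label{eq:comparison}
 \frac{\Vol B(p,r)}{r^n}\le 4\cdot3^n\,\frac{\Vol B(p,R)}{R^n}.
\end{equation}
\end{theorem}

Under nonpositive curvature, \eqref{eq:comparison} holds with constant one by G\"unther's comparison \cite{Gunther1960}. Round spheres show that a constant larger than one is needed in general. Letting $r\to0$ recovers Croke's inequality $\Vol B(p,R)\ge cR^n$ \cite{Croke1980}, with a different constant. What we need in addition is the other consequence of \eqref{eq:comparison}, an \emph{upper} bound of order $r^n$ for the volume of every small ball.

\subsection{Related work}

Widths and their relation to volume were studied by Gromov \cite{Gromov1983}. Guth proved the width--volume inequality for Euclidean domains in every codimension and observed that it fails for general closed manifolds \cite{Guth2007}. Glynn-Adey and Liokumovich \cite{GAL2017} and Sabourau \cite{Sabourau2017} bounded the hypersurface width under lower bounds on the Ricci curvature. Wu and Zhu bounded the least mass of a two-varifold in four-manifolds with vanishing first homology, under two-sided Ricci bounds and bounds on volume and diameter \cite{WZ2020}. Zhang and Zhu extended the filling estimate of \cite{NR2006} to manifolds with boundary \cite{ZZ2026}. We use their relative min--max theorem for the last assertion of Theorem~\ref{thm:domains}.

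The use of Santal\'o's formula for curvature-free volume estimates goes back to Berger \cite{Berger1980} and Croke \cite{Croke1980}. Sharp lower bounds for the volume of balls are the subject of conjectures of Berger; see the survey \cite{CK2003} and the recent preprint \cite{BVC2026}. We do not use that preprint and have not compared our argument with it. In particular, we claim no priority for Lemma~\ref{lem:flux} as a tool for lower volume bounds.

The maps in Section~\ref{sec:random} are random sums over all scales. That such sums have regular occupation densities is a classical principle in the theory of local times \cite{Berman1973,GH1980}. Our proof combines a martingale having finite range of dependence with a union bound over a grid, in the manner of Shmerkin and Suomala \cite{SS2018}. At a single scale we use the exponential shifts of Miller, Peng and Xu \cite{MPX2013}, which account for the logarithm.

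\subsection{Proof strategy and organization}

Consider first a three-manifold with $\iota=1$, so that we seek a function whose level surfaces all have controlled area. By the coarea formula, the level surfaces of a $1$-Lipschitz function have controlled area on average. A single level can still be large when much volume lies in a tiny ball, since the function is almost constant there. Theorem~\ref{thm:comparison} shows that this does not occur.

To prove that theorem, cut the geodesics meeting $B(p,R)$ into chords. Every chord minimizes, so its length is at most $2R$. A family of chords that comes close to $p$ must cross all the intermediate spheres. If one of these spheres has small area, most of the family crosses it obliquely and loses time. Comparing the time lost with the time available gives an integral inequality for the areas of the spheres (Lemma~\ref{lem:flux}). This inequality says that a certain average of the areas is monotone under change of scale, and \eqref{eq:comparison} follows.

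Next, at each dyadic scale $r$ we take a random function with uniformly distributed values and Lipschitz constant $C\log(2+\theta)/r$. Its values at points more than $2r$ apart are independent. We add these functions with amplitudes slightly smaller than their scales. A ball of radius $r$ has volume $O(r^3)$, and the corresponding term spreads this volume over an interval of length almost $r$. The fluctuations at the different scales are therefore summable, and for some outcome the pushforward of the volume has bounded density. A piecewise linear approximation then has only small level surfaces. The same computation applies to maps into $\R^m$ for every $m<n$.

Section~\ref{sec:inputs} states the results that we quote. Theorem~\ref{thm:comparison} is proved in Section~\ref{sec:comparison}, and the random maps are constructed in Section~\ref{sec:random}. Section~\ref{sec:mass} proves Theorems~\ref{thm:mass} and~\ref{thm:domains}. Section~\ref{sec:applications} treats sharpness and upper curvature bounds.

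\section{Sweepouts and min--max theory}
\label{sec:inputs}

In this section $\Omega$ is either $M$ or a compact connected domain in $M$ with nonempty smooth boundary. Let $\ZC_k(\Omega,\partial\Omega;\Zt)$ be the space of relative $k$-cycles with the flat topology, as in \cite[Section~2]{LMN2018}. We write $\Mass(T)$ for the mass of a cycle and $\|T\|$ for its mass measure. Almgren's isomorphism \cite{Almgren1962,LMN2018} identifies the $m$th homotopy group of this space with $H_n(\Omega,\partial\Omega;\Zt)$.

\begin{definition}\label{def:sweepout}
Let $I=[0,1]$. A \emph{sweepout} of $\Omega$ is a continuous map $\Phi:I^m\to\ZC_k(\Omega,\partial\Omega;\Zt)$ of bounded mass that vanishes on $\partial I^m$, corresponds to the fundamental class, and has no concentration of mass:
\[
 \lim_{s\downarrow0}\ \sup_{y,\,x}\|\Phi(y)\|(B(x,s))=0 .
\]
The width $W_k(\Omega)$ is the infimum of $\sup_y\Mass(\Phi(y))$ over all sweepouts.
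\end{definition}

A varifold in $\Omega$ is stationary with free boundary if its first variation is zero along all smooth vector fields that are tangent to $\partial\Omega$. For $\Omega=M$ this is ordinary stationarity.

\begin{theorem}\label{thm:minmax}
Let $\Phi$ be a sweepout of $\Omega$, and assume $k\ge2$ if $\partial\Omega\ne\varnothing$. There is an integral $k$-varifold $V$ in $\Omega$, stationary with free boundary, with
\[
 0<\|V\|(\Omega)\le3\sup_y\Mass(\Phi(y)).
\]
If $\Omega=M$, $k=n-1$ and $3\le n\le7$, then $V$ is supported on a smooth closed embedded minimal hypersurface.
\end{theorem}

\begin{proof}
Regard $\Phi$ as a map on $S^m$. By \cite[Theorems~2.10 and~2.11, Proposition~2.12]{LMN2018}, it is homotopic to a mass-continuous map whose masses are at most $\frac32\sup\Mass(\Phi)$. Subtract from this map its value at the base point. Since the cycles form a topological group, the result is a based mass-continuous map in the class of $\Phi$, with masses at most $3\sup\Mass(\Phi)$. For $\Omega=M$, the conclusion is now the Almgren--Pitts theorem \cite{Almgren1965}, \cite[Chapter~4]{Pitts1981}, with the regularity of \cite{Pitts1981,SchoenSimon1981}. For $\partial\Omega\ne\varnothing$ it is \cite[Corollary~3.8]{ZZ2026}.
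\end{proof}

We also need triangulations whose quality depends only on the dimension.

\begin{lemma}\label{lem:triangulation}
For every sufficiently small $\delta>0$ there are a finite simplicial complex, metrized so that each simplex is regular with edge length $\delta$, and a $C_n$-bilipschitz homeomorphism from this complex to $M$.
\end{lemma}

For small $\delta$ the metric $\delta^{-2}g$ has sectional curvatures in $[-1,1]$ and injectivity radius at least one. The lemma is then the consequence of \cite[Theorem~3]{BDG2018} stated in \cite[Section~3]{MW2018}. The allowed range of $\delta$ depends on the curvature of $M$, but $\delta$ will cancel from our estimates.

\section{Volume comparison below the injectivity radius}
\label{sec:comparison}

By continuity, it is enough to prove Theorem~\ref{thm:comparison} for $r<R<\iota/2$. Fix $p$ and $R$, and write $\rho=d(p,\cdot)$ and $B_t=B(p,t)$. For $0<t\le R$, let $a(t)$ be the area of the smooth sphere $\partial B_t$.

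Let $\lambda$ be the Liouville measure on the unit tangent bundle, normalized so that each fiber has measure one. Let $\lambda_t$ be the corresponding measure on the unit vectors based on $\partial B_t$. Thus $\lambda_t$ has total mass $a(t)$, and $d\lambda=d\lambda_t\,dt$. For a unit vector $\zeta$ put $\chi(\zeta)=|\langle\zeta,\nabla\rho\rangle|$, and let $\sigma$ be the mean of $\chi$ on a fiber, which depends only on $n$. We measure the sizes of spheres and balls by the numbers $\phi(t)$ and $\xi_t$ defined by
\begin{equation}\label{eq:sizes}
 \phi(t)^{n-1}=\sigma a(t)=\int\chi\,d\lambda_t,\qquad
 \xi_t^{\,n-1}=\frac{\Vol B_t}{t}.
\end{equation}

Let $\CC$ be the set of unit vectors on $\partial B_R$ that point strictly inward, with the nonatomic measure $\mu=\chi\,\lambda_R$. Each $\zeta\in\CC$ determines a \emph{chord} $\gamma_\zeta:[0,\ell(\zeta)]\to B_R$, which is the geodesic with initial velocity $\zeta$ stopped at its first return to $\partial B_R$. A geodesic segment with length in $(2R,\iota)$ minimizes, so it cannot have both endpoints in $B_R$. Hence every geodesic leaves $B_R$ in both directions, $\ell\le2R$, and all chords minimize. Santal\'o's formula \cite{Santalo1976,Croke1980} gives, for Borel functions $h\ge0$,
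\begin{equation}\label{eq:santalo}
 \int_{\{\rho<R\}}h\,d\lambda
 =\int_{\CC}\int_0^{\ell(\zeta)}h(\gamma_\zeta'(s))\,ds\,d\mu(\zeta).
\end{equation}
Let $b(\zeta)$ be the minimum of $\rho$ on the chord $\gamma_\zeta$. For a Borel set $\GG\subset\CC$, let $E(\GG)$ be the set of all velocity vectors of its chords.

\begin{lemma}\label{lem:crossing}
If $b\le s$ on $\GG$, then for almost every $t\in(s,R)$,
\begin{equation}\label{eq:crossing}
 \int_{E(\GG)}\chi\,d\lambda_t\ge2\mu(\GG).
\end{equation}
Moreover, $\phi(t)\ge\xi_r$ whenever $0<r<t<R$.
\end{lemma}

\begin{proof}
Let $s<t_1<t_2<R$. Along each chord of $\GG$, the function $\rho$ passes through $(t_1,t_2)$ once downward and once upward. The integral of $\chi=|(\rho\circ\gamma_\zeta)'|$ over the part of the chord where $t_1<\rho<t_2$ is therefore at least $2(t_2-t_1)$. By \eqref{eq:santalo}, the integral of the left side of \eqref{eq:crossing} over $(t_1,t_2)$ is at least $2(t_2-t_1)\mu(\GG)$. This proves \eqref{eq:crossing}.

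Now take $\GG=\{b\le r\}$. A chord minimizes, so it spends time at most $2r$ in $B_r$. Thus \eqref{eq:santalo} gives $\Vol B_r\le2r\mu(\GG)$. By \eqref{eq:sizes} and \eqref{eq:crossing}, $\xi_r^{\,n-1}\le2\mu(\GG)\le\phi(t)^{n-1}$ for almost every $t\in(r,R)$. Since $\phi$ is continuous, this holds for all such $t$.
\end{proof}

The least time needed to cross a sphere is expressed by the function
\begin{equation}\label{eq:Theta}
 \Theta(z)=(n-1)\int_0^{\min\{z,1\}}\frac{u^{n-2}}{\sqrt{1-u^2/z^2}}\,du
 \qquad(z>0).
\end{equation}
It is continuous and bounded. It is a multiple of $z^{n-1}$ on $(0,1]$, and it decreases to $1$ on $[1,\infty)$.

\begin{lemma}\label{lem:flux}
For every $\xi>0$,
\begin{equation}\label{eq:flux}
 \int_0^R\Theta\bigl(\phi(t)/\xi\bigr)\,dt
 \le R\min\bigl\{1,(\xi_R/\xi)^{n-1}\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: The most nearly radial vectors.}\enspace
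On each fiber, the function $y=\sqrt{1-\chi^2}$ has probability density
$(n-1)\sigma\,y^{n-2}(1-y^2)^{-1/2}$ on $[0,1]$. Put $x=\min\{1,\xi/\phi(t)\}$, and let $K_t$ be the set of unit vectors on $\partial B_t$ with $y\le x$. Integrating this density and substituting $y=u\xi/\phi(t)$ gives
\begin{equation}\label{eq:cap}
 \int_{K_t}\chi\,d\lambda_t=\min\{\phi(t),\xi\}^{n-1},\qquad
 \lambda_t(K_t)=\xi^{n-1}\Theta\bigl(\phi(t)/\xi\bigr).
\end{equation}
Since $\lambda_t(K_t)\le a(t)$, the left side of \eqref{eq:flux} is at most $\xi^{1-n}\Vol B_R=R(\xi_R/\xi)^{n-1}$. This proves the lemma when $\xi\ge\xi_R$.

\noindent\textbf{Step 2: The deepest chords.}\enspace
Let $\xi<\xi_R$. By \eqref{eq:santalo} we have $\Vol B_R\le2R\mu(\CC)$, so $\xi^{n-1}<2\mu(\CC)$. Because $\mu$ has no atoms, there are $s\in[0,R]$ and a Borel set $\GG$ with
\[
 \{b<s\}\subset\GG\subset\{b\le s\},\qquad 2\mu(\GG)=\xi^{n-1}.
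\]
Write $E=E(\GG)$. We claim that $\lambda_t(E)\ge\lambda_t(K_t)$ for almost every $t\in(0,R)$.

Every chord that meets $\{\rho<s\}$ belongs to $\GG$. Thus $E$ has full $\lambda_t$-measure for almost every $t<s$, and the claim holds there. For almost every $t>s$, Lemma~\ref{lem:crossing} and \eqref{eq:cap} give
$\int_E\chi\,d\lambda_t\ge\int_{K_t}\chi\,d\lambda_t$.
If $x=1$, this forces $E$ to have full measure, since $\chi>0$ almost everywhere. If $x<1$, put $\chi_0=\sqrt{1-x^2}>0$. We have $\chi\ge\chi_0$ on $K_t$ and $\chi<\chi_0$ elsewhere, so
\[
 \chi_0\,\lambda_t(E\setminus K_t)
 \ge\int_{E\setminus K_t}\chi\,d\lambda_t
 \ge\int_{K_t\setminus E}\chi\,d\lambda_t
 \ge\chi_0\,\lambda_t(K_t\setminus E).
\]
This proves the claim. Integrating it in $t$ and using \eqref{eq:santalo}, we obtain
\[
 \xi^{n-1}\int_0^R\Theta\bigl(\phi(t)/\xi\bigr)\,dt
 \le\lambda(E)=\int_{\GG}\ell\,d\mu\le2R\mu(\GG)=R\,\xi^{n-1}.
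 \qedhere
\]
\end{proof}

We now turn \eqref{eq:flux} into a monotonicity statement.

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
\noindent\textbf{Step 1: A primitive.}\enspace
Changing the order of integration in \eqref{eq:Theta} gives
\[
 G(z):=\int_0^z\bigl(1-\Theta(z')\bigr)\,dz'
 =(n-1)\int_0^1u^{n-2}\Bigl(z-\sqrt{(z^2-u^2)_+}\Bigr)\,du .
\]
In particular, $0\le G(z)\le z$. For $z\ge1\ge u$ we have
$z-\sqrt{z^2-u^2}\le u^2/z$ and $(1-u^2/z^2)^{-1/2}\ge1+u^2/(2z^2)$. Hence
\begin{equation}\label{eq:Gbound}
 \frac{G(z)}z\le\frac{n-1}{n+1}\,z^{-2}\le2\bigl(\Theta(z)-1\bigr)\qquad(z\ge1).
\end{equation}
Define
\[
 Q(\xi)=\int_0^R\frac{G(\phi(t)/\xi)}{\phi(t)}\,dt\qquad(\xi>0).
\]
Then $0\le Q(\xi)\le R/\xi$, so $Q(\xi)\to0$ as $\xi\to\infty$.

\noindent\textbf{Step 2: A lower bound for $Q$.}\enspace
Since $\Theta$ is bounded and continuous, we may differentiate under the integral. Lemma~\ref{lem:flux} gives
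\[
 -Q'(\xi)=\xi^{-2}\int_0^R\bigl(1-\Theta(\phi(t)/\xi)\bigr)\,dt
 \ge R\,\xi^{-2}\bigl(1-(\xi_R/\xi)^{n-1}\bigr)_+ .
\]
Thus $Q$ is nonincreasing. With $\bar\xi=\max\{\xi,\xi_R\}$, it follows that
\begin{equation}\label{eq:Qlower}
 Q(\xi)\ge\int_{\bar\xi}^\infty R\,\eta^{-2}\bigl(1-(\bar\xi/\eta)^{n-1}\bigr)\,d\eta
 =\frac{n-1}{n}\,\frac R{\bar\xi}.
\end{equation}

\noindent\textbf{Step 3: An upper bound for $Q$.}\enspace
Let $J=\{t\in(0,R):\phi(t)<\xi\}$, let $J'=(0,R)\setminus J$, and write $z=\phi(t)/\xi$. By \eqref{eq:flux},
\[
 \int_{J'}(\Theta(z)-1)\,dt\le\int_J(1-\Theta(z))\,dt\le|J|.
\]
Using $G(z)\le z$ on $J$ and \eqref{eq:Gbound} on $J'$, we find
\begin{equation}\label{eq:Qupper}
 \xi\,Q(\xi)=\int_0^R\frac{G(z)}{z}\,dt\le3|J|.
\end{equation}

\noindent\textbf{Step 4: Comparison of the two bounds.}\enspace
Take $\xi=\xi_r$. Then $J\subset(0,r]$ by Lemma~\ref{lem:crossing}. Set $\kappa=3n/(n-1)$. Inequalities \eqref{eq:Qlower} and \eqref{eq:Qupper} give
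\[
 \frac{\xi_r}{r}\le\kappa\,\frac{\max\{\xi_r,\xi_R\}}{R}.
\]
Note that $(\xi_t/t)^{n-1}=t^{-n}\Vol B_t$. If $\xi_r\le\xi_R$, we therefore obtain \eqref{eq:comparison} with constant $\kappa^{n-1}$. If $\xi_r>\xi_R$, then $R\le\kappa r$, and $\Vol B_r\le\Vol B_R$ gives \eqref{eq:comparison} with constant $\kappa^n$. Finally, $\kappa^n\le4\cdot3^n$.
\end{proof}

Apply the theorem once with outer radius $\iota/2$ and once with inner radius tending to zero. This gives the only information about the metric that is used in the next section.

\begin{corollary}\label{cor:regular}
For every $x\in M$ and $0<r\le\iota/2$,
\begin{equation}\label{eq:regular}
 c\,r^n\le\Vol B(x,r)\le C\theta\,r^n .
\end{equation}
\end{corollary}

\section{Maps with bounded volume density}
\label{sec:random}

Put $L=\log(2+\theta)$. We construct a Lipschitz map to $\R^m$ that spreads out the volume of a given set. The following lemma supplies one random function at each scale.

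\begin{lemma}\label{lem:field}
For $0<r\le\iota/4$ there is a random function $U:M\to[0,1]$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item For every $x$, the value $U(x)$ is uniformly distributed on $[0,1]$.
\item For every outcome, $\Lip U\le CL/r$.
\item The restrictions of $U$ to sets at pairwise distances greater than $2r$ are mutually independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\subset M$ be a maximal $r/2$-separated set. The open balls of radius $r/4$ about the points of $P\cap B(x,r)$ are disjoint and lie in $B(x,5r/4)$. By \eqref{eq:regular}, there is an integer $N\le C\theta$, independent of $x$, that bounds the number of these points. Put
\[
 T=\log(N+1)\le CL,\qquad\beta=2T/r .
\]
Let $e_p$, $p\in P$, be independent random variables on $[0,T]$ with density $e^{-t}/(1-e^{-T})$, and define
\[
 Y(x)=\max_{p\in P}\bigl(e_p-\beta\,d(x,p)\bigr).
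\]
This function is $\beta$-Lipschitz. Some point of $P$ lies within $r/2$ of $x$, so $Y(x)\ge-T$. The terms with $d(x,p)>r$ are less than $-T$. Hence $Y(x)$ depends only on the variables $e_p$ with $p\in P\cap B(x,r)$.

We next bound the density of $Y(x)$. For $p\in P\cap B(x,r)$, let $h_p$ and $D_p$ be the density and the distribution function of $e_p-\beta d(x,p)$. On the support of $h_p$ we have $h_p=1-D_p+1/(e^T-1)$, so $h_p\le1-D_p+1/N$ everywhere. The density of $Y(x)$ at $t$ is therefore
\[
 \sum_ph_p(t)\prod_{q\ne p}D_q(t)
 \le\sum_p\bigl(1-D_p(t)\bigr)\prod_{q\ne p}D_q(t)+1\le2,
\]
because the second sum is the probability that exactly one of the terms exceeds $t$.

Let $H_x$ be the distribution function of $Y(x)$, and put $U(x)=H_x(Y(x))$. Properties (i) and (iii) follow at once. Each $H_x$ is $2$-Lipschitz. Since $|Y(x)-Y(x')|\le\beta d(x,x')$ for every outcome, we also have $|H_x-H_{x'}|\le2\beta d(x,x')$. Thus $\Lip U\le4\beta$, which proves (ii).
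\end{proof}

\begin{proposition}\label{prop:density}
Let $0<r\le\iota/4$, and let $\nu$ be the restriction of the Riemannian volume to an open subset of $M$. Put $K=\nu(M)+\theta r^n$. There is a map $f:M\to\R^m$ with
\begin{equation}\label{eq:density}
 \Lip f\le CL/r,\qquad f_\#\nu\le CK\,dy,
\end{equation}
where $dy$ is Lebesgue measure on $\R^m$.
\end{proposition}

\begin{proof}
We choose the terms of a series one at a time. At each stage we bound the density obtained by averaging over the terms that remain to be chosen.

\noindent\textbf{Step 1: Scales and averaged densities.}\enspace
Set
\[
 \alpha=\frac{2n}{2n-1},\qquad r_j=2^{-j}r,\qquad a_j=2^{-\alpha j}\quad(j\ge0).
\]
Then $1<\alpha\le4/3$ and $\sum_ja_j\le2$. Since $m\le n-1$, we also have $n-m\alpha\ge1/2$. Hence \eqref{eq:regular} gives a dimensional constant $C_1$ with
\begin{equation}\label{eq:localmass}
 a_{j+1}^{-m}\,\nu\bigl(B(x,2r_j)\bigr)\le C_1K\,2^{-j/2}
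 \qquad(x\in M,\ j\ge0).
\end{equation}

Let $Z_0,Z_1,\ldots$ be independent and uniform on $I^m$, and let $\psi_j$ be the density of $\sum_{l\ge j}a_lZ_l$. Then
\begin{equation}\label{eq:kernels}
 \psi_j(y)=\EE\,\psi_{j+1}(y-a_jZ_j),\qquad
 0\le\psi_j\le a_j^{-m},\qquad \Lip\psi_j\le Ca_j^{-m-1}.
\end{equation}
The last inequality holds because $\psi_j$ is the convolution of the uniform density on $a_jI^m$ with a function bounded by $a_{j+1}^{-m}$.

We shall choose maps $u_j:M\to I^m$ with $\Lip u_j\le CL/r_j$. Given $u_0,\ldots,u_{j-1}$, put
\[
 f_j=\sum_{l<j}a_lu_l,\qquad
 g_j(y)=\int_M\psi_j\bigl(y-f_j(x)\bigr)\,d\nu(x).
\]
The function $g_j$ vanishes outside $[0,2]^m$. Let $\eps_j=\eps_0\,2^{-j/8}$, with $\eps_0$ determined by $\sum_j\eps_j=1/2$. For a dimensional constant $\Lambda\ge\max\{2,C_1\}$, fixed in Step~3, we shall arrange that
\begin{equation}\label{eq:induction}
 g_j\le\Lambda K\Bigl(\frac12+\sum_{l<j}\eps_l\Bigr)\le\Lambda K .
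\end{equation}
This holds for $j=0$, since $g_0=\nu(M)\psi_0\le K$.

\noindent\textbf{Step 2: The increment at one point.}\enspace
Suppose that $u_0,\ldots,u_{j-1}$ are fixed and that \eqref{eq:induction} holds. Let $U:M\to I^m$ have independent coordinates, each given by Lemma~\ref{lem:field} at scale $r_j$. If we take $u_j=U$, the increment $\Delta=g_{j+1}-g_j$ at a fixed point $y$ is $\Delta(y)=\int X\,d\nu$, where
\[
 X(x)=\psi_{j+1}\bigl(y-f_j(x)-a_jU(x)\bigr)-\psi_j\bigl(y-f_j(x)\bigr).
\]
By \eqref{eq:kernels} and Lemma~\ref{lem:field}(i),
\begin{equation}\label{eq:X}
 \EE X(x)=0,\qquad |X(x)|\le a_{j+1}^{-m},\qquad
 \EE|X(x)|\le2\psi_j\bigl(y-f_j(x)\bigr).
\end{equation}

Let $q=24n^2$. Then $\EE\,\Delta(y)^q$ is the integral of $\EE[X(x_1)\cdots X(x_q)]$ over $M^q$. Given $(x_1,\ldots,x_q)$, join two indices when the corresponding points are at distance at most $2r_j$. By Lemma~\ref{lem:field}(iii), the expectation factors over the components of this graph. It is zero if some component is a single index. Otherwise there are $s\le q/2$ components, and we choose a rooted spanning tree in each. By \eqref{eq:X}, the absolute value of the expectation is at most
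\[
 \bigl(a_{j+1}^{-m}\bigr)^{q-s}\prod_{i\text{ a root}}2\psi_j\bigl(y-f_j(x_i)\bigr).
\]
For a fixed rooted forest, integrate this bound over the tuples in which all its edges have length at most $2r_j$, beginning at the leaves. Each vertex other than a root contributes at most $C_1K2^{-j/2}$ by \eqref{eq:localmass}. Each root contributes $2g_j(y)\le2\Lambda K$. The number of forests depends only on $q$. Since $s\le q/2$ and $C_1\le\Lambda$, we conclude that
\[
 \EE\,\Delta(y)^q\le C\bigl(\Lambda K^2\,2^{-j/2}\bigr)^{q/2}.
\]
As $q$ is even, Markov's inequality gives
\begin{equation}\label{eq:tail}
 \PP\bigl(|\Delta(y)|>\tfrac12\Lambda K\eps_j\bigr)
 \le C\Lambda^{-q/2}\,2^{-jq/8}=C\Lambda^{-q/2}\,2^{-3n^2j}.
\end{equation}
The constant $C$ here does not depend on $\Lambda$, $j$ or $y$.

\noindent\textbf{Step 3: The increment at all points.}\enspace
By \eqref{eq:kernels}, every outcome satisfies
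$\Lip\Delta\le CKa_j^{-m-1}\le CK\,2^{2nj}$.
Choose a grid in $[0,2]^m$ of mesh $c\,2^{-3nj}$, with $c$ so small that $\Delta$ varies by at most $K\eps_j/2$ on each cell. The grid has at most $C\,2^{3n^2j}$ points. By \eqref{eq:tail}, the probability that $|\Delta|>\frac12\Lambda K\eps_j$ at some grid point is at most $C\Lambda^{-q/2}$. Fix $\Lambda$ so large that this is less than one. Some outcome then satisfies $|\Delta|\le\Lambda K\eps_j$ on all of $\R^m$. We take this outcome as $u_j$, and \eqref{eq:induction} holds for $j+1$.

\noindent\textbf{Step 4: The limit.}\enspace
The maps $f_j$ converge uniformly to $f=\sum_ja_ju_j$. Since $\alpha>1$,
\[
 \Lip f\le\frac{CL}{r}\sum_{j\ge0}2^{(1-\alpha)j}\le\frac{CL}r .
\]
The probability densities $\psi_j$ are supported in $[0,2a_j]^m$, so the measures $g_j\,dy$ converge weakly to $f_\#\nu$. Thus \eqref{eq:induction} gives $f_\#\nu\le\Lambda K\,dy$.
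\end{proof}

\section{Mass estimates via maps with small fibers}
\label{sec:mass}

The coarea formula and Proposition~\ref{prop:density} control almost every fiber of $f$. A sweepout requires a bound on every fiber, so we pass to a piecewise linear map.

Identify $M$ with a complex given by Lemma~\ref{lem:triangulation}. Call $F:M\to\R^m$ \emph{generic} if it is affine on each simplex and maps any $m+1$ vertices of one simplex to affinely independent points. Any assignment of values at the vertices becomes generic after an arbitrarily small perturbation. A generic map has rank $m$ on every $n$-simplex and on every $(n-1)$-simplex.

\begin{lemma}\label{lem:sweep}
Let $F$ be generic, and let $\Omega$ be $M$ or a compact connected domain with smooth boundary. As $y$ ranges over a cube containing $F(M)$ in its interior, the sets $\Omega\cap F^{-1}(y)$ define a sweepout of $\Omega$ with masses at most $\sup_y\HH^k(\Omega\cap F^{-1}(y))$.
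\end{lemma}

\begin{proof}
This is the standard construction; compare \cite{Guth2007}. In an $n$-simplex $\tau$, the fibers are the sections of $\tau$ by a family of parallel $k$-planes. None of these planes lies in the hyperplane of a facet, because $F$ has rank $m$ on the facets. After the planes are translated to a fixed one, the indicator functions of the sections therefore vary continuously in $L^1$. Hence the sum $\Phi(y)$ of the sections over all $\tau$ is a flat-continuous family of mod-two $k$-chains. For $y$ outside the image of the $(m-1)$-skeleton, the boundaries of the sections cancel in pairs along the facets. By continuity, every $\Phi(y)$ is a cycle. There are finitely many simplices, so the mass of $\Phi(y)$ in a ball of radius $s$ is $O(s^k)$, uniformly in $y$ and in the center.

To find the Almgren class, take a fine cubical grid in general position in $\R^m$, and assign to each cell its preimage under $F$. This is a chain map that raises dimension by $k$ and agrees with $\Phi$ at the vertices. Its masses on cells of positive dimension tend to zero with the mesh. The Almgren class is thus represented by the sum of the preimages of the top cells, which is $M$.

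Restriction to $\Omega$ does not increase mass or flat distance, and it commutes with the boundary operator modulo $\partial\Omega$. The same argument therefore applies to the restricted family and gives the class of $(\Omega,\partial\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domains}]
Choose an open set $O\supset\Omega$ of volume at most $2v$, and let $\nu$ be the volume restricted to $O$. Apply Proposition~\ref{prop:density} with
\[
 r=\min\bigl\{\iota/4,\ (v/\theta)^{1/n}\bigr\}.
\]
Then $K\le3v$. We obtain a map $f$ with $f_\#\nu\le Cv\,dy$ and $\Lip f\le\Gamma$, where $\Gamma=CL/r$.

Take the triangulation of Lemma~\ref{lem:triangulation} with $\delta$ so small that every simplex meeting $\Omega$ lies in $O$. Let $F$ be a generic map with $|F-f|\le\Gamma\delta$ at the vertices. Fix $y\in\R^m$, and let $\tau$ be an $n$-simplex that meets $\Omega\cap F^{-1}(y)$. Then $y$ is a convex combination of the values of $F$ at the vertices of $\tau$, so $|f-y|\le C\Gamma\delta$ throughout $\tau$. The union of all such simplices consequently has volume at most $Cv(\Gamma\delta)^m$. Each has volume at least $c\delta^n$, so their number is at most $Cv\,\Gamma^m\delta^{-k}$. In each of them the fiber is a planar section of measure at most $C\delta^k$. Hence
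\[
 \HH^k\bigl(\Omega\cap F^{-1}(y)\bigr)\le Cv\,\Gamma^m
 \le CL^m\bigl(v\,\iota^{-m}+\theta^{m/n}v^{k/n}\bigr),
\]
which is \eqref{eq:fibers}. If $\Omega$ is a connected domain with nonempty smooth boundary and $k\ge2$, Lemma~\ref{lem:sweep} and Theorem~\ref{thm:minmax} give the required varifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Take $\Omega=M$ in the preceding proof. By \eqref{eq:ratios},
\[
 \theta^{m/n}\Vol(M)^{k/n}\le2^m\Vol(M)\,\iota^{-m},\qquad
 L\le C\log(2+w).
\]
Lemma~\ref{lem:sweep} therefore gives a sweepout of $M$ whose masses are bounded by the right side of \eqref{eq:width}. The remaining assertions follow from Theorem~\ref{thm:minmax}.
\end{proof}

\section{Sharpness and geometric applications}
\label{sec:applications}

Congruence covers show that both the linear dependence on volume and the logarithm in Theorem~\ref{thm:mass} are needed. In the next proposition, the constants may depend on the manifold being covered, but not on $j$.

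\begin{proposition}\label{prop:sharp}
In each of the following cases there are closed $n$-manifolds $M_j$, with injectivity radii $\iota_j$ and ratios $w_j\to\infty$, for which the stated quantity is at least
\[
 c\,\Vol(M_j)\left(\frac{\log(2+w_j)}{\iota_j}\right)^{n-k}.
\]
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item The width $W_k(M_j)$, for $n\ge3$ and $k=n-1$.
\item The mass of every nonzero stationary integral $k$-varifold in $M_j$, for $n=16$ and $k\in\{14,15\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M_j$ be principal congruence covers, with volumes tending to infinity, of a closed arithmetic manifold. In case (i) take a real hyperbolic manifold defined by a quadratic form, and in case (ii) an octonionic hyperbolic manifold. For large $j$ we have $\iota_j\ge c\log\Vol(M_j)$ by \cite[3.C.6]{Gromov1996}; see also \cite{Murillo2019}. Exponential volume growth in the universal cover gives $\iota_j\le C\log\Vol(M_j)$. Thus $w_j\to\infty$ and $\log(2+w_j)\le C\iota_j$. It suffices to bound each quantity below by $c\Vol(M_j)$.

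In case (i), the first Laplace eigenvalues of the $M_j$ are bounded away from zero \cite{BurgerSarnak1991}, and hence so are their Cheeger constants \cite{Buser1982}. A sweepout by hypersurfaces consists of the boundaries of a family of regions that varies continuously from the empty set to $M_j$. One of these regions has half the volume, so $W_{n-1}(M_j)\ge c\Vol(M_j)$. In case (ii), the bound is the theorem of Fr\k{a}czyk and Lowe \cite{FL2024}: a nonzero stationary integral varifold of codimension one or two in a closed octonionic hyperbolic manifold has mass at least a fixed multiple of the ambient volume.
\end{proof}

Theorem~\ref{thm:mass} also applies under an upper curvature bound with no lower one.

\begin{corollary}\label{cor:upper}
Suppose that the sectional curvature of $M$ is at most one. Either $M$ has a closed geodesic of length less than $2\pi$, or for every $1\le k\le n-1$ it contains a nonzero stationary integral $k$-varifold of mass at most
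\[
 C_n\Vol(M)\log^{n-k}\bigl(2+\Vol(M)\bigr).
\]
\end{corollary}

\begin{proof}
If there is no such geodesic, Klingenberg's lemma \cite{Klingenberg1959} gives $\iota\ge\pi$. For fixed volume, the right side of \eqref{eq:mass} is decreasing in $\iota$.
\end{proof}

\begin{remark}
We do not claim that \eqref{eq:mass} is sharp for every pair $(n,k)$. For $k=1$ it is weaker than the estimate of \cite{NR2004}, which does not assert a bound for the width. Our results also leave aside the question of when the least mass, as opposed to the width, is bounded by the volume alone.
\end{remark}

\end{document}
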